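# Adaptive discretisations with memory are instance optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** An adaptive discretisation is instance optimal if, on every problem, it matches the accuracy of the best mesh of comparable size up to constants. We give a refinement rule with this property. Each cell accumulates its share of the estimated error over time, and is split when the total reaches a threshold. Interleaved with an accelerated gradient method, the rule solves the continuous Lasso to certified accuracy $\varepsilon$ in $\tilde O(\varepsilon^{-1/2})$ iterations, on a mesh within a constant factor of the smallest one that can certify this accuracy. No sparsity or non-degeneracy is assumed. For periodic kernels we prove a matching lower bound on the number of kernel evaluations used by any deterministic method. The same rule makes the standard finite element loop instance optimal, without coarsening, in every dimension and polynomial degree.

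## 1 Introduction

An adaptive method minimises a convex energy $\mathrm E$ on a sequence of meshes $\mathbb M^0,\mathbb M^1,\dots$ which it builds as it runs. Write $\#\mathbb M$ for the number of splits needed to create a mesh, and $\mathrm{err}(\mathbb M)$ for its error. The strongest guarantee one can ask for is *instance optimality*: there are constants $c,C>0$, independent of the data, such that

$$\#\mathbb M^*<c\,\#\mathbb M^n\quad\Longrightarrow\quad \mathrm{err}(\mathbb M^n)\le C\,\mathrm{err}(\mathbb M^*)\tag{1}$$

for all $n$ and all meshes $\mathbb M^*$. The competitor $\mathbb M^*$ may be designed with full knowledge of the solution.

Chambolle and Tovey [10] showed that FISTA [4] tolerates a discretisation which changes between iterations, even if the minimiser lies outside the Hilbert space. For the continuous Lasso in dimension $d$ they proved the rate $N^{-2/(1+d)}$. Their experiments show large savings in time and memory, but their theory gives no better bound for adaptive meshes than for uniform ones. They identify the difficulty as a trade-off between refining visible structure and searching for structure which has not yet appeared.

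We resolve this trade-off with a rule whose analysis needs neither strong convexity nor a contraction of the error. It has two main consequences.

- For the continuous Lasso, a single accelerated loop satisfies an oracle inequality against all meshes at every iteration (Theorem 3). It certifies accuracy $\varepsilon$ with $O(\mathcal N(\varepsilon))$ cells, where $\mathcal N(\varepsilon)$ is the size of the smallest certifying mesh. The constant depends only on $d$. Theorem 4 shows that this number of kernel evaluations is also necessary, instance by instance.
- For finite elements, the usual solve–estimate–mark–refine loop satisfies (1) in any dimension (Theorem 2). For the Poisson problem, $C$ can be taken arbitrarily close to 1.

For measures, Chizat [11] obtained the rate $\log N/N^2$ with entropic geometries, leaving aside the cost of discretisation. Conditional gradient methods [7, 21] call on a global maximisation at each step. The closest work to ours is by Flinth, de Gournay and Weiss [14]. They bound the size of adaptive dyadic meshes under non-degeneracy assumptions, solving each discrete problem exactly. Instance-dependent bounds like ours are known for the certified maximisation of one function [2, 16], and cell-wise curvature bounds are used in semi-infinite programming [15].

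For finite elements, Dörfler's marking [13] gives optimal algebraic rates [8, 9, 23], which is weaker than (1). Near-best meshes can be produced by adding coarsening steps [5], based on a tree algorithm whose indicators also depend on their history [6]. Without coarsening, (1) was proved by Diening, Kreuzer and Stevenson [12] and extended in [17, 18]. Those proofs use the combinatorics of bisection in two dimensions. We know of no earlier result of this kind for $d\ge3$.

Our counting argument adapts the pricing method of Bar-Yehuda and Even for covering problems [3]. A randomised relative is adaptive sampling for clustering [1].

### 1.1 Outline

Section 2 fixes notation and states the refinement rule. Section 3 explains the argument, and Section 4 proves the abstract result. Section 5 treats finite elements and Section 6 treats the Lasso. The longer computations are in the appendices.

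## 2 Definitions and notation

Fix a finite initial mesh $\mathbb M^0$ and a rule which splits any cell $\omega$ into finitely many children. A *mesh* $\mathbb M$ is obtained from $\mathbb M^0$ by finitely many splits. It has $|\mathbb M|$ cells. We write $\mathbb I(\mathbb M)$ for the set of cells which were split to obtain it, and $\#\mathbb M=|\mathbb I(\mathbb M)|$. For any mesh $\mathbb M^*$,

$$\text{a cell outside }\mathbb I(\mathbb M^*)\text{ is a cell of }\mathbb M^*\text{ or a descendant of one.}\tag{2}$$

We may restrict attention to a class of *admissible* meshes, for example conforming ones. Each admissible mesh has an error $\mathrm{err}(\mathbb M)\ge0$ and computable indicators $\eta_\omega\geq0$ for $\omega\in\mathbb M$. For a set of cells $\mathbb S$, put

$$\eta(\mathbb M;\mathbb S)=\sum_{\omega\in\mathbb M\cap\mathbb S}\eta_\omega,\qquad \eta(\mathbb M)=\eta(\mathbb M;\mathbb M).$$

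We write $t_+=\max(t,0)$. Constants denoted $c_d$, $C_d$ or $O_d(\cdot)$ depend only on $d$.

> **Algorithm 1: Marking with memory**
>
> Choose $\beta\in[0,1)$ and give every cell a balance $b_\omega=0$. For $n=0,1,\dots$:
> 1. Solve on $\mathbb M^n$ and compute the indicators. Stop if they all vanish.
> 2. Let $\lambda_n$ be the smallest number with $\sum_{\omega\in\mathbb M^n}(\eta_\omega-\lambda_n)_+\le\beta\,\eta(\mathbb M^n)$.
> 3. Add $\min(1,\eta_\omega/\lambda_n)$ to $b_\omega$ for each $\omega\in\mathbb M^n$.
> 4. Mark the cells with $b_\omega\ge1$. Split them, and any others needed for admissibility, to obtain $\mathbb M^{n+1}$.

Equality holds in line 2, and $0<\lambda_n\le\max_\omega\eta_\omega$. Every cell with $\eta_\omega\ge\lambda_n$ is marked. The marked set is therefore non-empty and satisfies Dörfler's condition: it carries at least $\beta\,\eta(\mathbb M^n)$. The new feature is that cells with smaller indicators keep their balance.

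## 3 General proof recipe

**Step 1: Paying for refinement.** Each marked cell has received a deposit of at least 1. It is therefore enough to bound the total deposit.

**Step 2: Capping the competitor's share.** Fix $\mathbb M^*$. A cell stops receiving deposits once it is split, so the cells of $\mathbb I(\mathbb M^*)$ receive $O(\#\mathbb M^*)$ over the entire run.

**Step 3: Localising the error.** While the current mesh is much worse than $\mathbb M^*$, a fixed fraction of the estimated error lies in $\mathbb I(\mathbb M^*)$. For elliptic problems this observation is due to Stevenson [23]. With Step 2, it bounds the total deposit by $O(\#\mathbb M^*)$.

**Step 4: Degenerate problems.** For the Lasso we create the localisation by discounting the penalty on each cell by its interpolation uncertainty. Mass then moves to any cell which might hide a better solution, and this mass pays for the refinement.

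**Step 5: Avoiding exact solves.** The localisation is only needed on average over time. It can be supplied by the iterates of an accelerated method, because refinement only improves that method's Lyapunov function.

## 4 Proof of optimality

Steps 1 and 2 are recorded in the following lemma.

**Lemma 1.** *Suppose that balances start at 0, that deposits are non-negative and go only to cells of the current mesh, and that a cell is marked and split as soon as its balance is at least 1. Suppose that no balance exceeds $b$. Then the number of marked cells is at most the total deposit. For every mesh $\mathbb M^*$, the cells of $\mathbb I(\mathbb M^*)$ receive at most $b\,\#\mathbb M^*$ in total.*

*Proof.* A cell is marked at most once, and then holds at least 1. Each of the $\#\mathbb M^*$ cells of $\mathbb I(\mathbb M^*)$ holds at most $b$. ∎

Algorithm 1 satisfies these assumptions with $b=2$. For Step 3 we assume that, for all admissible $\mathbb M$ and $\mathbb M^*$,

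- **(H1)** $\eta(\mathbb M)\le C_1\,\mathrm{err}(\mathbb M)$;
- **(H2)** $\mathrm{err}(\mathbb M)\le C_0\,\mathrm{err}(\mathbb M^*)+C_2\,\eta(\mathbb M;\mathbb I(\mathbb M^*))$;
- **(H3)** $\#\mathbb M^n$ is at most $C_3$ times the number of cells marked before step $n$.

**Theorem 1.** *Assume (H1)–(H3). Fix $\delta>0$, set $\gamma=\delta/((1+\delta)C_1C_2)$, and run Algorithm 1 with $\beta\le\gamma/2$. Then for all $n$ and all admissible $\mathbb M^*$,*

$$\#\mathbb M^*<\frac{\gamma}{4C_3}\,\#\mathbb M^n\quad\Longrightarrow\quad \mathrm{err}(\mathbb M^n)\le(1+\delta)C_0^2\,\mathrm{err}(\mathbb M^*).$$

*Proof.* Suppose that the conclusion fails, and let $j<n$. No cell of $\mathbb M^n$ belongs to $\mathbb I(\mathbb M^j)$, so (H2) gives $\mathrm{err}(\mathbb M^n)\le C_0\,\mathrm{err}(\mathbb M^j)$. Hence $\mathrm{err}(\mathbb M^j)>(1+\delta)C_0\,\mathrm{err}(\mathbb M^*)$. By (H2) and (H1),

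$$\eta(\mathbb M^j;\mathbb I(\mathbb M^*))\ge\frac{\delta}{(1+\delta)C_2}\,\mathrm{err}(\mathbb M^j)\ge\gamma\,\eta(\mathbb M^j).$$

The deposit on $\omega$ at step $j$ equals $(\eta_\omega-(\eta_\omega-\lambda_j)_+)/\lambda_j$. The total deposit at this step is thus at most $\eta(\mathbb M^j)/\lambda_j$, and the cells of $\mathbb I(\mathbb M^*)$ receive at least $(\gamma-\beta)\eta(\mathbb M^j)/\lambda_j$.

These cells therefore receive at least a fraction $\gamma/2$ of all deposits made before step $n$. By Lemma 1, the total deposit, and hence the number of marked cells, is at most $4\#\mathbb M^*/\gamma$. Now (H3) gives $\#\mathbb M^n\le4C_3\#\mathbb M^*/\gamma$. ∎

The choice $\beta=0$ needs no knowledge of the constants and works for all $\delta$ at once. If the algorithm stops, (H2) shows that its last mesh is within a factor $C_0$ of every admissible mesh.

## 5 General examples

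### 5.1 The Poisson problem in any dimension

Let $\Omega\subset\mathbb R^d$, $d\geq2$, be a bounded Lipschitz polyhedron and let $g\in L^2(\Omega)$. Let $u^*$ minimise $\frac12\|\nabla u\|^2-\langle g,u\rangle$ over $H^1_0(\Omega)$.

Admissible meshes are the conforming meshes obtained by newest vertex bisection from an initial triangulation satisfying the matching condition of [24]. Line 4 of Algorithm 1 takes the smallest such refinement. Let $u_{\mathbb M}$ be the minimiser among continuous piecewise polynomials of degree $p\ge1$ in $H_0^1(\Omega)$. With $h_\omega=|\omega|^{1/d}$, define

$$\eta_\omega=h_\omega^2\|g+\Delta u_{\mathbb M}\|^2_{L^2(\omega)}+h_\omega\|[\partial_n u_{\mathbb M}]\|^2_{L^2(\partial\omega\cap\Omega)},\qquad \mathrm{osc}_\omega=h_\omega^2\min_{\deg q<p}\|g-q\|^2_{L^2(\omega)}.$$

As in [12], we measure the total error

$$\mathrm{err}(\mathbb M)=\|\nabla(u^*-u_{\mathbb M})\|^2+\sum_{\omega\in\mathbb M}\mathrm{osc}_\omega .$$

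We use the following published facts. Their constants do not depend on $g$.

- **(F1)** $\eta(\mathbb M)\le C\,\mathrm{err}(\mathbb M)$ and $\mathrm{err}(\mathbb M)\le C\,\eta(\mathbb M)$ [9].
- **(F2)** If an admissible $\hat{\mathbb M}$ refines $\mathbb M$, then $\|\nabla(u_{\hat{\mathbb M}}-u_{\mathbb M})\|^2\le C\,\eta(\mathbb M;\mathbb I(\hat{\mathbb M}))$ [9].
- **(F3)** The *overlay* of admissible meshes $\mathbb M$ and $\mathbb M^*$, whose split cells are $\mathbb I(\mathbb M)\cup\mathbb I(\mathbb M^*)$, is admissible [9, 23].
- **(F4)** Property (H3) holds for any choice of marked cells [5, 24].
- **(F5)** If the marked cells always satisfy Dörfler's condition with a fixed $\beta>0$, then $\mathrm{err}(\mathbb M^n)\le Cq^n\,\mathrm{err}(\mathbb M^0)$ for some $q<1$ depending on $\beta$ [9].

**Theorem 2.** *There is $c>0$, depending only on $\mathbb M^0$ and $p$, with the following property. For all $g\in L^2(\Omega)$, $\delta\in(0,1]$ and $0\le\beta\le c\delta$, Algorithm 1 satisfies*

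$$\#\mathbb M^*<c\,\delta\,\#\mathbb M^n\quad\Longrightarrow\quad\mathrm{err}(\mathbb M^n)\le(1+\delta)\,\mathrm{err}(\mathbb M^*)$$

*for all $n$ and all admissible $\mathbb M^*$. If $\beta>0$, then $O(\log(1/\varepsilon))$ solves reduce the error by a factor $\varepsilon$.*

*Proof.* Properties (H1) and (H3) follow from (F1) and (F4). Let $\hat{\mathbb M}$ be the overlay of $\mathbb M$ and $\mathbb M^*$. Its finite element space contains those of both meshes, and $\mathbb M\cap\mathbb I(\hat{\mathbb M})=\mathbb M\cap\mathbb I(\mathbb M^*)$. Galerkin orthogonality and (F2) give

$$\begin{aligned}\|\nabla(u^*-u_{\mathbb M})\|^2&=\|\nabla(u^*-u_{\hat{\mathbb M}})\|^2+\|\nabla(u_{\hat{\mathbb M}}-u_{\mathbb M})\|^2\\&\le\|\nabla(u^*-u_{\mathbb M^*})\|^2+C\,\eta(\mathbb M;\mathbb I(\mathbb M^*)).\end{aligned}$$

On cells of $\mathbb M\cap\mathbb I(\mathbb M^*)$ we use $\mathrm{osc}_\omega\le\eta_\omega$. Splitting a cell does not increase the sum of oscillations. By (2), the other cells of $\mathbb M$ therefore contribute at most $\sum_{\omega\in\mathbb M^*}\mathrm{osc}_\omega$.

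This proves (H2) with $C_0=1$, and Theorem 1 applies. The last claim is (F5). ∎

### 5.2 Other problems

Symmetry and linearity are not essential. The three inequalities below are the stability, discrete reliability and quasi-monotonicity properties from the axiomatic theory [8].

**Corollary 1.** *Assume (H3) and (F3). Suppose that whenever an admissible $\hat{\mathbb M}$ refines an admissible $\mathbb M$, there is $D\ge0$ with*

$$\eta(\mathbb M;\hat{\mathbb M})^{1/2}\le\eta(\hat{\mathbb M};\mathbb M)^{1/2}+CD,\qquad D^2\le C\,\eta(\mathbb M;\mathbb I(\hat{\mathbb M})),\qquad \eta(\hat{\mathbb M})\le C\,\eta(\mathbb M).$$

*Then Algorithm 1 satisfies (1) with $\mathrm{err}=\eta$, for all sufficiently small $\beta\geq0$.*

*Proof.* Property (H1) is trivial. Let $\hat{\mathbb M}$ be the overlay of $\mathbb M$ and $\mathbb M^*$. Apply the first two inequalities to $(\mathbb M,\hat{\mathbb M})$ and the third to $(\mathbb M^*,\hat{\mathbb M})$. This gives

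$$\eta(\mathbb M)\le2C\,\eta(\mathbb M^*)+(1+2C^3)\,\eta(\mathbb M;\mathbb I(\mathbb M^*)),$$

which is (H2). ∎

Quasi-orthogonality, which [8] needs in order to prove optimal rates, is not used.

## 6 L1 penalised reconstruction

### 6.1 Setting

Let $\Omega=[0,1]^d$. We minimise

$$\mathrm E(u)=f(\mathsf Au)+\mu\|u\|,\qquad \mathsf Au=\int_\Omega\psi\,\mathrm du,$$

over signed measures, where $\|u\|$ is the total variation norm and $\mu>0$. The function $f:\mathbb R^m\to[0,\infty)$ is convex with 1-Lipschitz gradient, so $|\nabla f|^2\le2f$. The kernel belongs to the class

$$\mathbb K_\Lambda=\{\psi:\Omega\to\mathbb R^m\ :\ |\psi|\le1,\ \nabla\langle\xi,\psi\rangle\text{ is }\Lambda\text{-Lipschitz whenever }|\xi|\le1\},\qquad\Lambda>0.$$

We assume that $f(0)\le\mu\le2$, which is a normalisation. If $R=f(0)/\mu>0$, replacing $(f,\mu)$ by $(R^{-2}f(R\,\cdot),\mu/R)$ gives $f(0)=\mu$. If then $\mu>2$, the zero measure is optimal.

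A minimiser $u^*$ exists by weak-\* compactness, and $\|u^*\|\le1$. Write $\mathrm E^*=\mathrm E(u^*)$. Define the dual energy and the slack by

$$\mathrm D(\varphi)=-f^*(-\varphi),\qquad \sigma_\varphi(x)=\mu-|\langle\varphi,\psi(x)\rangle| .$$

By the optimality conditions, $\varphi^*=-\nabla f(\mathsf Au^*)$ satisfies

$$\mathrm D(\varphi^*)=\mathrm E^*,\qquad\sigma_{\varphi^*}\ge0,\qquad|\varphi^*|\le2.\tag{3}$$

Cells are closed dyadic cubes, each with $2^d$ children, and all meshes are admissible. The *uncertainty* of a cell is

$$e_\omega=\tfrac\Lambda2\operatorname{diam}(\omega)^2 .$$

We take $\mathbb M^0$ to be the coarsest uniform mesh with $e_\omega\le\mu$.

### 6.2 The best mesh

A mesh certifies a lower bound on $\mathrm E^*$ when some dual vector has enough slack to cover the uncertainty of every cell. We therefore set

$$\mathrm{gap}(\mathbb M)=\inf_{\varphi}\Big\{\mathrm E^*-\mathrm D(\varphi)+\max_{\omega\in\mathbb M}\max_{x\in\omega}\big(2e_\omega-\sigma_\varphi(x)\big)_+\Big\},$$

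$$\mathcal N(\varepsilon)=\min\{|\mathbb M|:\mathrm{gap}(\mathbb M)\le\varepsilon\}.$$

Theorem 4 will show that $\mathcal N$ is intrinsic to the problem.

Given $\varphi$ with $\sigma_\varphi\ge0$, let $\mathbb M_{\varphi,\varepsilon}$ be obtained by splitting cells for as long as $2e_\omega>\varepsilon+\min_\omega\sigma_\varphi$. Then

$$\mathrm{gap}(\mathbb M_{\varphi,\varepsilon})\le\mathrm E^*-\mathrm D(\varphi)+\varepsilon.\tag{4}$$

Taking $\varphi=\varphi^*$ shows that $\mathcal N(\varepsilon)=O(\varepsilon^{-d/2})$ for every problem.

Call the problem *non-degenerate* if $\sigma_{\varphi^*}\ge c\operatorname{dist}(\cdot,X)^2$ for some finite set $X$ and $c>0$. In that case only boundedly many cubes of each size are split, so $\mathcal N(\varepsilon)=O(\log(1/\varepsilon))$.

**Lemma 2.** *(a) We have $\mathcal N(\varepsilon/4)\le2^d\mathcal N(\varepsilon)$.*

*(b) Suppose that $\psi$ is the restriction of a $\mathbb Z^d$-periodic function which satisfies the bounds of $\mathbb K_{\Lambda_0}$ on $\mathbb R^d$, where $\Lambda_0\le\Lambda$. Let $|\varphi|\le2$, $\sigma_\varphi\ge0$ and $\mathrm E^*-\mathrm D(\varphi)\le\varepsilon$. Then $(\sigma_\varphi+\varepsilon)^{1/2}$ is $\sqrt{\Lambda_0}$-Lipschitz, and*

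$$\mathcal N(2\varepsilon)\le|\mathbb M^0|+C_d\int_\Omega\Big(\frac{\Lambda}{\sigma_\varphi+\varepsilon}\Big)^{d/2}\mathrm dx.$$

The proof is in Appendix B.

### 6.3 Accelerated descent with refinement

An *atom* is a triple $(\omega,v,s)$, where $\omega$ is a cell, $v$ is one of its vertices and $s=\pm1$. Given a mesh $\mathbb M$, a vector $\theta\in\mathbb R^m$ and $\tau\ge0$, we give each atom with $\omega\in\mathbb M$ the weight

$$w(\omega,v,s)=2^{-d-2}|\omega|\exp\big(s\langle\theta,\psi(v)\rangle-\tau(\mu-e_\omega)\big).$$

The term $\mu-e_\omega$ is the discounted penalty of Step 4. Put

$$Z=\tfrac12+\sum w,\qquad S_{\mathbb M}(\theta,\tau)=\log Z,\qquad p(\mathbb M,\theta,\tau)=w/Z.$$

For any non-negative weights $p$ on atoms, let $|p|$ be their sum and $p(\omega)$ the sum over the atoms of $\omega$. Define

$$z[p]=\sum p(\omega,v,s)\,s\,\delta_v,\qquad e[p]=\sum_\omega p(\omega)\,e_\omega .$$

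Without line 3, the method below would be accelerated dual averaging with the entropy [20, 25].

> **Algorithm 2: Accelerated descent with memory**
>
> Choose $\lambda>0$. Set $a_n=\frac{n+1}2$, $\tau_0=1$ and $\tau_n=\tau_{n-1}+a_n$. Start from $\theta_0=0$, $u_0=0$ and zero balances. For $n=1,2,\dots$:
> 1. Set $z_{n-1}=z[p(\mathbb M^{n-1},\theta_{n-1},\tau_{n-1})]$ and $\bar u_n=(\tau_{n-1}u_{n-1}+a_nz_{n-1})/\tau_n$.
> 2. Set $\varphi_n=-\nabla f(\mathsf A\bar u_n)$ and $\theta_n=\theta_{n-1}+a_n\varphi_n$.
> 3. Starting from $\mathbb M^{n-1}$, let $t$ run from 0 to 1. Write $\mathbb M_t$ for the current mesh and $p_t=p(\mathbb M_t,\theta_n,\tau_n)$. Deposit on each $\omega\in\mathbb M_t$ at the rate $a_n\,p_t(\omega)\,e_\omega/\lambda$, and split a cell when its balance reaches 1. Call the final mesh $\mathbb M^n$.
> 4. Set $\bar p_n=\int_0^1p_t\,\mathrm dt$ and $u_n=(\tau_{n-1}u_{n-1}+a_nz[\bar p_n])/\tau_n$.

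Line 3 is a finite computation. It deposits at most $a_n\mu/\lambda$, so it makes finitely many splits. During this line, the weights of a surviving cell are constant and only $Z$ changes. Each balance is therefore an affine function of the common clock $\int\mathrm dt/Z$. The splits can be processed with a priority queue, and $\bar p_n$ is read off from the lifetimes of the cells on this clock.

Iteration $n$ thus costs one evaluation of $f$ and $\nabla f$, plus $O_d(|\mathbb M^n|(m+\log|\mathbb M^n|))$ real-arithmetic operations. The kernel is evaluated only at vertices.

We have $\tau_N=(N^2+3N+4)/4\ge a_N^2$. Define

$$L_N=3+d\log\big(1+3\tau_N(2+d\Lambda)\big),\qquad r_N=\frac{L_N+2}{\tau_N}=O\Big(\frac{\log N}{N^2}\Big),$$

together with the computable quantities

$$\underline{\mathrm E}_N=\frac1{\tau_N}\Big(\sum_{n=1}^Na_n\mathrm D(\varphi_n)-S_{\mathbb M^N}(\theta_N,\tau_N)-L_N\Big),\qquad \nu_N=\frac1{\tau_N}\sum_{n=1}^Na_n\bar p_n .$$

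Note that $u_N=z[\nu_N]$ and $|\nu_N|\le1$. The next lemma is Step 5. It is proved in Appendix A and does not depend on when cells are split.

**Lemma 3.** *For all $N\ge1$ we have $\underline{\mathrm E}_N\le\mathrm E^*$ and*

$$f(\mathsf Au_N)+\mu|\nu_N|-e[\nu_N]\le\underline{\mathrm E}_N+r_N .\tag{5}$$

**Theorem 3.** *For every $\lambda>0$ and $N\ge1$, Algorithm 2 satisfies $\underline{\mathrm E}_N\le\mathrm E^*\le\mathrm E(u_N)$ and*

$$\max\Big\{\mathrm E(u_N)-\underline{\mathrm E}_N,\ \frac{\lambda\,\#\mathbb M^N}{\tau_N}\Big\}\le2r_N+\inf_{\mathbb M^*}\Big\{\mathrm{gap}(\mathbb M^*)+\frac{2\lambda\,\#\mathbb M^*}{\tau_N}\Big\}.$$

*Proof.* Fix $\mathbb M^*$ and write $\nu=\nu_N$. The balance of a cell $\omega$ is $\tau_N\nu(\omega)e_\omega/\lambda$, and it never exceeds 1. Lemma 1 gives

$$\frac{\lambda\,\#\mathbb M^N}{\tau_N}\le e[\nu],\qquad\sum_{\omega\in\mathbb I(\mathbb M^*)}\nu(\omega)e_\omega\le\frac{\lambda\,\#\mathbb M^*}{\tau_N}.\tag{6}$$

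Take any $\varphi$ with $\mathrm D(\varphi)$ finite, and put

$$\zeta=\max_{\omega\in\mathbb M^*}\max_{x\in\omega}(2e_\omega-\sigma_\varphi(x))_+ .$$

Every atom satisfies $\sigma_\varphi(v)\ge-\zeta$. If its cell lies outside $\mathbb I(\mathbb M^*)$, then (2) gives the stronger bound $\sigma_\varphi(v)\ge2e_\omega-\zeta$. The Fenchel inequality and (6) yield

$$\begin{aligned}f(\mathsf Au_N)+\mu|\nu|&\ge\mathrm D(\varphi)+\sum\nu(\omega,v,s)\,\sigma_\varphi(v)\\&\ge\mathrm D(\varphi)-\zeta+2e[\nu]-\frac{2\lambda\,\#\mathbb M^*}{\tau_N}.\end{aligned}$$

By Lemma 3, the left-hand side is at most $\mathrm E^*+r_N+e[\nu]$. Optimising over $\varphi$ gives

$$e[\nu]\le r_N+\mathrm{gap}(\mathbb M^*)+\frac{2\lambda\,\#\mathbb M^*}{\tau_N}.$$

With (6), this bounds $\#\mathbb M^N$. Finally, $\|u_N\|\le|\nu|$, so (5) gives $\mathrm E(u_N)-\underline{\mathrm E}_N\le r_N+e[\nu]$. ∎

For example, take $\lambda=1$ on a non-degenerate problem. In any dimension, the certified error after $N$ iterations is $O(\log N/N^2)$ and the mesh has $O(\log N)$ cells. For general problems, a doubling search finds the right $\lambda$.

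**Corollary 2.** *For every $\psi\in\mathbb K_\Lambda$ and $\varepsilon\in(0,1]$, one can compute a measure $u$ and a number $\underline{\mathrm E}$ with*

$$\underline{\mathrm E}\le\mathrm E^*\le\mathrm E(u)\le\underline{\mathrm E}+\varepsilon .$$

*Write $\mathcal N=\mathcal N(\varepsilon)$. The method uses $O_d(\mathcal N)$ cells and kernel evaluations. It makes $O_d(1+\log\mathcal N)$ runs of at most*

$$N=O_d\Big(\sqrt{\varepsilon^{-1}\log((2+\Lambda)/\varepsilon)}\Big)$$

*iterations each, and performs $O_d(N\mathcal N(m+\log\mathcal N))$ operations besides evaluating $f$, $\nabla f$ and $\psi$.*

*Proof.* Let $\varepsilon'=\varepsilon/5$, and let $N$ be the first index with $r_N\le\varepsilon'$. For $B=|\mathbb M^0|,2|\mathbb M^0|,4|\mathbb M^0|,\dots$, run $N$ iterations with $\lambda=\varepsilon'\tau_N/B$. Abandon a run once it has made more than $5B$ splits. Stop at the first completed run with $\mathrm E(u_N)-\underline{\mathrm E}_N\le\varepsilon$.

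If $B\ge\mathcal N(\varepsilon')$, the right-hand side in Theorem 3 is at most $5\varepsilon'$, so the run is completed and succeeds. By Lemma 2(a), the last value of $B$ is therefore at most $2\mathcal N(\varepsilon')\le2\cd4^d\mathcal N$. Each run uses $O_d(B)$ cells, and the costs sum geometrically. ∎

### 6.4 A lower bound for all methods

We now compare with arbitrary deterministic methods. A method knows $f$, $\mu$ and $\Lambda$, evaluates $\psi$ and $\nabla\psi$ at adaptively chosen points, and has unlimited computing power. Call it *$\varepsilon$-reliable* if it returns $\mathrm E^*$ to within $\varepsilon$ for every kernel in $\mathbb K_\Lambda$. The method of Corollary 2 is $\varepsilon$-reliable.

**Theorem 4.** *There are $c_d,C_d>0$ with the following property. Let $\psi$ be $\mathbb Z^d$-periodic with $|\psi|\le\frac12$, and suppose that $\nabla\langle\xi,\psi\rangle$ is $c_d\mu\Lambda$-Lipschitz on $\mathbb R^d$ whenever $|\xi|\le1$. If an $\varepsilon$-reliable method uses $K$ evaluation points on this kernel, then*

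$$\mathcal N(\varepsilon)\le C_d\,\mu^{-d/2}\,\big(K+|\mathbb M^0|\big).$$

The proof is in Appendix B. The hypothesis keeps $\psi$ away from the boundary of the class, so that there is room to perturb it. A similar margin appears in [2].

For these kernels, Corollary 2 is optimal on each instance, up to the size of the initial mesh and a factor depending only on $d$ and $\mu$. This factor does not depend on $m$, on $\varepsilon$ or on the structure of the minimiser.

## 7 Conclusions and outlook

Letting cells accumulate their indicators makes adaptive refinement instance optimal. For the continuous Lasso, this comes together with an accelerated rate, a computable error bound and a matching lower bound on kernel evaluations. For finite elements, it gives (1) without coarsening in every dimension.

The results have limits. They concern the new marking rule, and do not show that Dörfler's rule alone is instance optimal. Algorithm 2 uses an entropic geometry rather than the Hilbert geometry of [10]. We do not claim that its number of iterations is optimal; see [19] for gradient complexity when all other computation is free. The constants grow rapidly with $d$, and we report no numerical experiments.

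A natural next problem is total variation denoising, for which we do not know an indicator with the localisation property of Step 3.

## References

1. Aggarwal, A., Deshpande, A., Kannan, R.: Adaptive sampling for k-means clustering. APPROX-RANDOM (2009)
2. Bachoc, F., Cesari, T., Gerchinovitz, S.: Instance-dependent bounds for zeroth-order Lipschitz optimization with error certificates. NeurIPS (2021)
3. Bar-Yehuda, R., Even, S.: A linear-time approximation algorithm for the weighted vertex cover problem. J. Algorithms **2** (1981)
4. Beck, A., Teboulle, M.: A fast iterative shrinkage-thresholding algorithm for linear inverse problems. SIAM J. Imaging Sci. **2** (2009)
5. Binev, P., Dahmen, W., DeVore, R.: Adaptive finite element methods with convergence rates. Numer. Math. **97** (2004)
6. Binev, P., DeVore, R.: Fast computation in adaptive tree approximation. Numer. Math. **97** (2004)
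7. Bredies, K., Pikkarainen, H.K.: Inverse problems in spaces of measures. ESAIM COCV **19** (2013)
8. Carstensen, C., Feischl, M., Page, M., Praetorius, D.: Axioms of adaptivity. Comput. Math. Appl. **67** (2014)
9. Cascón, J.M., Kreuzer, C., Nochetto, R.H., Siebert, K.G.: Quasi-optimal convergence rate for an adaptive finite element method. SIAM J. Numer. Anal. **46** (2008)
10. Chambolle, A., Tovey, R.: "FISTA" in Banach spaces with adaptive discretisations. arXiv:2101.09175 (2021)
11. Chizat, L.: Convergence rates of gradient methods for convex optimization in the space of measures. arXiv:2105.08368 (2021)
12. Diening, L., Kreuzer, C., Stevenson, R.: Instance optimality of the adaptive maximum strategy. Found. Comput. Math. **16** (2016)
13. Dörfler, W.: A convergent adaptive algorithm for Poisson's equation. SIAM J. Numer. Anal. **33** (1996)
14. Flinth, A., de Gournay, F., Weiss, P.: Grid is good: adaptive refinement algorithms for off-the-grid total variation minimization. Preprint (2023)
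15. Floudas, C.A., Stein, O.: The adaptive convexification algorithm: a feasible point method for semi-infinite programming. SIAM J. Optim. **18** (2007)
16. Hansen, P., Jaumard, B., Lu, S.-H.: On the number of iterations of Piyavskii's global optimization algorithm. Math. Oper. Res. **16** (1991)
17. Innerberger, M., Praetorius, D.: Instance-optimal goal-oriented adaptivity. Comput. Methods Appl. Math. **21** (2021)
18. Kreuzer, C., Schedensack, M.: Instance optimal Crouzeix–Raviart adaptive finite element methods for the Poisson and Stokes problems. IMA J. Numer. Anal. **36** (2016)
19. Loginov, T., Gasnikov, A., Dorn, Y., Shestakov, A., Tupitsa, N., Osmanov, O., Dvinskikh, D.: The complexity of convex optimization with mismatched geometry. arXiv:2609.32910 (2026)
20. Nesterov, Y.: Smooth minimization of non-smooth functions. Math. Program. **103** (2005)
21. Pieper, K., Walter, D.: Linear convergence of accelerated conditional gradient algorithms in spaces of measures. arXiv:1904.09218 (2019)
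22. Stein, E.M.: Singular Integrals and Differentiability Properties of Functions. Princeton University Press (1970)
23. Stevenson, R.: Optimality of a standard adaptive finite element method. Found. Comput. Math. **7** (2007)
24. Stevenson, R.: The completion of locally refined simplicial partitions created by bisection. Math. Comp. **77** (2008)
25. Tseng, P.: On accelerated proximal gradient methods for convex-concave optimization. Manuscript (2008)

## A Proof of Lemma 3

### A.1 The partition function

The function $S_{\mathbb M}$ is a log-sum-exp of linear forms, so it is jointly convex in $(\theta,\tau)$. With $p=p(\mathbb M,\theta,\tau)$,

$$\nabla_\theta S_{\mathbb M}=\mathsf Az[p],\qquad\partial_\tau S_{\mathbb M}=-c[p],\qquad\text{where }c[p]=\mu|p|-e[p].$$

Its Hessian in $\theta$ is the covariance of a random vector of norm at most 1. Hence $\nabla_\theta S_{\mathbb M}$ is 1-Lipschitz in $\theta$.

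**Lemma 4.** *Let $|\theta|\le3\tau$.*

*(a) If $\mathbb M'$ refines $\mathbb M$, then $S_{\mathbb M'}(\theta,\tau)\le S_{\mathbb M}(\theta,\tau)$.*

*(b) We have*

$$S_{\mathbb M}(\theta,\tau)\ge\big(\max_\Omega|\langle\theta,\psi\rangle|-\tau\mu\big)_+-3-d\log\big(1+3\tau(2+d\Lambda)\big).$$

*Proof.* (a) It suffices to split one cube $\omega$ and to consider one sign $s$. Put $\phi=s\langle\theta,\psi\rangle$, and let $I$ denote multilinear interpolation at the vertices of $\omega$. Applying the one-dimensional interpolation bound in each coordinate gives, on $\omega$,

$$\phi-I\phi\le\tfrac18\Lambda|\theta|\operatorname{diam}(\omega)^2\le\tfrac34\tau e_\omega .$$

Each child $\omega'$ has $e_{\omega'}=e_\omega/4$. By Jensen's inequality,

$$\exp(\phi+\tau e_{\omega'})\le\exp(I\phi+\tau e_\omega)\le I\big[\exp(\phi+\tau e_\omega)\big].$$

Sum this over the vertices of all children, with weights $2^{-d}|\omega'|$. The trapezoidal rule is exact for multilinear functions, so the right-hand side sums to $2^{-d}|\omega|\sum_v\exp(\phi(v)+\tau e_\omega)$, where $v$ runs over the vertices of $\omega$. Thus $Z$ does not increase.

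(b) Refine uniformly and pass to the limit in (a). This gives

$$Z\ge\tfrac12+\tfrac14\sum_{s=\pm1}\int_\Omega\exp\big(s\langle\theta,\psi\rangle-\tau\mu\big)\,\mathrm dx .$$

Choose $s$ and $x_0$ so that $\phi(x_0)=\max_\Omega|\langle\theta,\psi\rangle|$. For $y\in\Omega$ and $h\in(0,1]$, the bound on the gradient gives

$$\phi(x_0+h(y-x_0))\ge(1-h)\phi(x_0)+h\phi(y)-\tfrac12hd\Lambda|\theta|\ge\phi(x_0)-h|\theta|(2+d\Lambda).$$

Take $h=(1+3\tau(2+d\Lambda))^{-1}$. Then $\phi\ge\phi(x_0)-1$ on a subset of $\Omega$ of volume $h^d$. The claim follows from this, $Z\ge\frac12$ and $1+\log4\le3$. ∎

### A.2 One iteration

All the measures in Algorithm 2 have norm at most 1. Hence $|\varphi_n|\le|\nabla f(0)|+1\le3$ and $|\theta_n|\le3(\tau_n-1)$.

Write $S_n=S_{\mathbb M^n}(\theta_n,\tau_n)$. Fix an iteration $n$ and a time $t\in[0,1]$, and put $\xi=\mathsf A(z[p_t]-z_{n-1})$. Since $|\xi|\le2$, we have $|\theta_{n-1}+\xi|\le3\tau_{n-1}$. We use, in turn, smoothness, Lemma 4(a), convexity at $(\theta_n,\tau_n)$, and Lemma 4(a) again:

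$$\begin{aligned}
S_{n-1}+\langle\mathsf Az_{n-1},\xi\rangle+\tfrac12|\xi|^2
&\ge S_{\mathbb M^{n-1}}(\theta_{n-1}+\xi,\tau_{n-1})\\
&\ge S_{\mathbb M_t}(\theta_{n-1}+\xi,\tau_{n-1})\\
&\ge S_{\mathbb M_t}(\theta_n,\tau_n)+\langle\mathsf Az[p_t],\xi-a_n\varphi_n\rangle+a_nc[p_t]\\
&\ge S_n+\langle\mathsf Az[p_t],\xi-a_n\varphi_n\rangle+a_nc[p_t].
\end{aligned}$$

Rearrange and average over $t$. Writing $\bar z_n=z[\bar p_n]$ and using the convexity of the squared norm, we obtain

$$\tfrac12|\mathsf A(\bar z_n-z_{n-1})|^2-a_n\langle\varphi_n,\mathsf A\bar z_n\rangle+a_nc[\bar p_n]\le S_{n-1}-S_n.\tag{7}$$

The tangent of $f$ at $\mathsf A\bar u_n$ is $\ell_n(y)=\mathrm D(\varphi_n)-\langle\varphi_n,y\rangle$. We have $\ell_n\le f$, $u_n-\bar u_n=\frac{a_n}{\tau_n}(\bar z_n-z_{n-1})$ and $a_n^2\le\tau_n$. The smoothness of $f$ gives

$$\begin{aligned}\tau_nf(\mathsf Au_n)&\le\tau_n\ell_n(\mathsf Au_n)+\tfrac12|\mathsf A(\bar z_n-z_{n-1})|^2\\&\le\tau_{n-1}f(\mathsf Au_{n-1})+a_n\ell_n(\mathsf A\bar z_n)+\tfrac12|\mathsf A(\bar z_n-z_{n-1})|^2.\end{aligned}$$

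Combining this with (7),

$$\tau_nf(\mathsf Au_n)-\tau_{n-1}f(\mathsf Au_{n-1})+a_nc[\bar p_n]\le a_n\mathrm D(\varphi_n)+S_{n-1}-S_n.\tag{8}$$

### A.3 Summation

We have $f(0)\le2$. Also $S_0\le0$, because $e_\omega\le\mu$ on $\mathbb M^0$. Summing (8) gives

$$\tau_N\big(f(\mathsf Au_N)+c[\nu_N]\big)\le2+\sum_{n=1}^Na_n\mathrm D(\varphi_n)-S_N=\tau_N(\underline{\mathrm E}_N+r_N),$$

which is (5).

Since $\|u^*\|\le1$, Lemma 4(b) gives $S_N+L_N\ge\langle\theta_N,\mathsf Au^*\rangle-\tau_N\mu\|u^*\|$. Using $\ell_n\le f$ and $f\ge0$, we conclude that

$$\tau_N\underline{\mathrm E}_N\le\sum_{n=1}^Na_n\ell_n(\mathsf Au^*)+\tau_N\mu\|u^*\|\le\tau_N\mathrm E^*. \qquad∎$$

## B Proofs of Lemma 2 and Theorem 4

We use the standard fact that a non-negative function $F$ on $\mathbb R^d$ with $L$-Lipschitz gradient satisfies $|\nabla F|^2\le2LF$.

### B.1 Proof of Lemma 2

(a) Let $\mathbb M'$ be obtained by splitting every cell of $\mathbb M$. This divides each uncertainty by 4. Given $\varphi$, put $\varphi'=\frac34\varphi^*+\frac14\varphi$. By concavity and (3),

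$$\mathrm E^*-\mathrm D(\varphi')\le\tfrac14(\mathrm E^*-\mathrm D(\varphi)),\qquad\sigma_{\varphi'}\ge\tfrac14\sigma_\varphi .$$

Hence $\mathrm{gap}(\mathbb M')\le\frac14\mathrm{gap}(\mathbb M)$, while $|\mathbb M'|=2^d|\mathbb M|$.

(b) The two functions $F_\pm=\mu\pm\langle\varphi,\psi\rangle$ are non-negative on $\mathbb R^d$ and have $2\Lambda_0$-Lipschitz gradients. Each $(F_\pm+\varepsilon)^{1/2}$ is therefore $\sqrt{\Lambda_0}$-Lipschitz. So is their minimum, which is $(\sigma_\varphi+\varepsilon)^{1/2}$.

By (4), $\mathcal N(2\varepsilon)\le|\mathbb M_{\varphi,\varepsilon}|$. Let $\omega$ be a cell of this mesh which is not in $\mathbb M^0$, and let $D$ be its diameter. Its parent was split, so the parent contains a point where $(\sigma_\varphi+\varepsilon)^{1/2}<2\sqrt\Lambda D$. Hence $(\sigma_\varphi+\varepsilon)^{1/2}\le4\sqrt\Lambda D$ throughout $\omega$. The cell thus contributes at least $(4\sqrt d)^{-d}$ to the integral. ∎

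### B.2 Proof of Theorem 4

Put $\Lambda_0=c_d\mu\Lambda$, where $c_d$ will be chosen small. Let $X$ be the set of evaluation points used on $\psi$. We may assume that $X$ is non-empty, by adding a point if necessary. Let $\rho=\operatorname{dist}(\cdot,X)$.

**A kernel which the method cannot distinguish from $\psi$.** By [22, Chapter VI, Theorem 2], there is a function $\tilde\rho$, smooth outside $X$, with

$$C_d^{-1}\rho\le\tilde\rho\le C_d\rho,\qquad|\nabla\tilde\rho|\le C_d,\qquad|\nabla^2\tilde\rho|\le C_d/\rho .$$

For $\kappa>0$, define

$$b=\frac{\kappa\tilde\rho^2}{1+\kappa\tilde\rho^2},\qquad\tilde\psi=(1+b)\psi .$$

Then $0\le b\le1$, and $b$ and $\nabla b$ vanish on $X$. Differentiation shows that $|\nabla b|\le C_d\sqrt\kappa$ and that $\nabla b$ is $C_d\kappa$-Lipschitz.

For $|\xi|\le1$, the function $\frac12+\langle\xi,\psi\rangle$ takes values in $[0,1]$, so $|\nabla\langle\xi,\psi\rangle|^2\le2\Lambda_0$. By the product rule, $\nabla\langle\xi,\tilde\psi\rangle$ is $C_d'(\Lambda_0+\kappa)$-Lipschitz for some $C_d'\ge1$. Take $\kappa=\Lambda/(2C_d')$ and $c_d\le1/(4C_d')$. Since $\mu\le2$ and $|\psi|\le\frac12$, it follows that $\tilde\psi\in\mathbb K_\Lambda$.

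The method receives the same answers for $\psi$ and $\tilde\psi$. The two optimal values therefore differ by at most $2\varepsilon$. Let $\varphi$ be the dual solution (3) for $\tilde\psi$. Then

$$|\varphi|\le2,\qquad\mathrm E^*-\mathrm D(\varphi)\le2\varepsilon,\qquad(1+b)|\langle\varphi,\psi\rangle|\le\mu\ \text{ on }\Omega .$$

Its slack for the original kernel consequently satisfies

$$\sigma_\varphi\ge\frac{\mu b}{1+b}\ge\frac\mu3\min(1,\kappa\tilde\rho^2).\tag{9}$$

**Counting.** By Lemma 2(b), applied with $2\varepsilon$, the function $\ell=((\sigma_\varphi+2\varepsilon)/\Lambda_0)^{1/2}$ is 1-Lipschitz. Let $U=\{x\in\Omega:\sigma_\varphi(x)<\mu/3\}$. On $U$, (9) gives

$$\rho^2\le\frac{3C_d^2\,\sigma_\varphi}{\mu\kappa}\le6C_d^2C_d'c_d\,\ell^2\le\frac{\ell^2}{4},$$

provided that $c_d$ is small enough.

Each $x\in U$ therefore has a point $y\in X$ with $|x-y|\le\ell(x)/2$. The Lipschitz bound then gives $|x-y|\le\ell(y)$ and $\ell(x)\ge\frac23\ell(y)$. So each $y\in X$ accounts for at most $C_d$ of the integral $\int_U\ell^{-d}$. Hence

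$$\int_U\Big(\frac{\Lambda}{\sigma_\varphi+2\varepsilon}\Big)^{d/2}\mathrm dx=\Big(\frac\Lambda{\Lambda_0}\Big)^{d/2}\int_U\ell^{-d}\,\mathrm dx\le C_d\,\mu^{-d/2}|X| .$$

Outside $U$, the integrand is at most $(3\Lambda/\mu)^{d/2}$. The definition of $\mathbb M^0$ and $\mu\le2$ give $\Lambda^{d/2}\le2^d|\mathbb M^0|$. Combining both parts of Lemma 2, we obtain

$$\mathcal N(\varepsilon)\le2^d\mathcal N(4\varepsilon)\le C_d\,\mu^{-d/2}\big(K+|\mathbb M^0|\big). \qquad∎$$
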